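\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Rounding, absorption, and Vizing's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Vizing's theorem holds in the Borel setting for all amenable groups: a Schreier graph of maximum degree $\Delta$ arising from a Borel action of such a group has a Borel proper edge colouring with $\Delta+1$ colours. The conclusion extends to all uniformly Borel amenable graphs and to all graphs of finite asymptotic separation index, and the latter case yields the Baire measurable Vizing theorem. The method resembles the absorption of the remainder in Kerr's theory of almost finiteness. It rests on a Borel version of the Beck--Fiala rounding theorem, which we derive from amenability.
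\end{abstract}

\maketitle

\section{Introduction}

The colouring theory of graphs of maximum degree $\Delta$ starts from two bounds, the first given by the greedy algorithm and the second by a theorem of Vizing \cite{Viz64}:
\begin{enumerate}
\item the vertices can be properly coloured with $\Delta+1$ colours,
\item the edges can be properly coloured with $\Delta+1$ colours.
\end{enumerate}
The greedy algorithm never revises a decision. Vizing's argument, on the other hand, makes room for each new edge by recolouring a fan and an alternating path, and the path can be arbitrarily long.

The difference becomes decisive when the graph is Borel and the colouring is required to be Borel as well. Kechris, Solecki, and Todorcevic showed that (i) survives \cite{KecSolTod99}, which gives a Borel edge colouring with $2\Delta-1$ colours. Marks showed that this number cannot be lowered, even for acyclic graphs \cite{Mar16}, and his examples can be made hyperfinite \cite{ConJacMarSewTuc20}. He also raised the question of whether (ii) is restored if one is allowed to discard a null set or a meagre set (see also \cite{KecMar20}). The strongest general results known to us are the following:
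\begin{enumerate}
\item[(iii)] $\Delta+1$ colours suffice off a null set, as was proved by Greb\'ik and Pikhurko for invariant measures \cite{GrePik20} and by Greb\'ik in general \cite{Gre25},
\item[(iv)] $\Delta+2$ colours suffice off a meagre set, by a theorem of Qian and Weilacher \cite{QiaWei22}, and $\Delta+1$ suffice there in the bipartite case, by a theorem of Bowen and Weilacher \cite{BowWei23},
\item[(v)] $\Delta+1$ colours suffice everywhere if the graph has subexponential growth, by a theorem of Bernshteyn and Dhawan \cite{BerDha25}.
\end{enumerate}
This leaves two problems. One is to remove the extra colour in (iv). The other is to decide whether the growth condition in (v) can be relaxed to amenability, so as to cover the Schreier graphs of all Borel actions of finitely generated amenable groups.

We solve both. In Corollary~\ref{C-amenable} we obtain a Borel edge colouring with $\Delta+1$ colours for every uniformly Borel amenable graph. This class includes the graphs of subexponential growth and the Schreier graphs of all Borel actions, free or not, of amenable groups. In Corollary~\ref{C-Baire} we obtain the same bound for graphs of finite asymptotic separation index, and hence for every bounded degree Borel graph off a meagre set.

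Our approach has a parallel in Kerr's work on almost finiteness \cite{Ker20}. There one covers most of the space by towers with F{\o}lner shapes and then disposes of the remainder by moving it, piecewise and disjointly, into a small portion of the towers that has been reserved for the purpose. Such moves are assembled from injections chosen inside individual F{\o}lner sets, where it is enough to count (Theorems~7.2 and 9.2 of \cite{Ker20}). Absorbing the remainder then turns an approximate tiling into an exact one (Theorem~10.2 of \cite{Ker20}). Glasner and Liu \cite{GlaLiu26} and Elek and Tim\'ar \cite{EleTim26} have recently shown that these tilings exist for all free zero-dimensional and Borel actions of amenable groups. We will not use their theorems. The resemblance to Kerr's mechanism appears in two places.

The first is a rounding theorem. Beck and Fiala proved that a vector in $[0,1]^n$ can be rounded to one in $\{0,1\}^n$ so that its image under a given matrix moves, in each coordinate, by no more than the largest $\ell^1$-norm of a column \cite{BecFia81}. Their proof compares the total number of rows with the total number of columns, which is meaningless for an infinite matrix. We replace this count by injections chosen inside F{\o}lner sets, and obtain in Theorem~\ref{T-rounding} a Borel version with constant $4$. All that follows depends only on this rounding property, which also holds under finite asymptotic separation index.

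The second is the absorption itself. The remainder is now a sparse set of uncoloured edges, and the available moves are the multi-step Vizing chains of \cite{GrePik20,Ber22,Chr23}. From those papers we also take the basic observation that such a chain can be continued in many ways but traced back in only a few. In (v), subexponential growth is used to make the chains terminate. We let them run forever, and arrange instead that they never meet. To do this we reserve a sparse set of \emph{hubs} and move the remainder, together with the hubs themselves, disjointly into the hubs (Theorem~\ref{T-absorption}). Each uncoloured edge is then passed from hub to hub until it is either coloured or has left every finite set.

After fixing notation in Section~\ref{S-notation}, we define the rounding property in Section~\ref{S-rounding} and verify it for the two classes of graphs. Section~\ref{S-independent} uses it to produce independent sets, and Section~\ref{S-absorption} proves the absorption theorem for an abstract branching system. In Section~\ref{S-chains} we show that Vizing chains form such a system, and in Section~\ref{S-colouring} we deduce the colouring theorems.

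\section{General notation and terminology}\label{S-notation}

Throughout the paper $G$ is a Borel graph of finite maximum degree on a standard Borel space $X$. Graphs have neither loops nor multiple edges. We write $d$ for the path metric of $G$, which takes the value $\infty$ between different components. A set of vertices in a graph or directed graph is \emph{independent} if no two of its members are adjacent, in either direction.

A Borel graph or directed graph on a standard Borel space $V$ is \emph{controlled} by $G$ if there are an integer $R\geq 1$ and a Borel map $\pi:V\to X$, with fibres of uniformly bounded finite cardinality, such that $d(\pi(v),\pi(w))\leq R$ whenever $v$ and $w$ are adjacent. We call $R$ a \emph{control constant}. A controlled graph has bounded degree.

We will often use the fact that a Borel graph of bounded degree has a Borel proper vertex colouring with finitely many colours \cite{KecSolTod99}. Choices from finite sets are always made using fixed Borel linear orders. Together with the Luzin--Novikov theorem, this ensures that all of the objects constructed below are Borel.

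\section{Amenability and rounding}\label{S-rounding}

\begin{definition}\label{D-rounding}
Let $C>0$. We say that $G$ has \emph{$C$-rounding} if the following holds. Let $I$ and $J$ be standard Borel spaces and $a:I\times J\to\mathbb{R}$ a Borel function such that
\begin{enumerate}
\item the graph on $I\sqcup J$ which joins $i$ to $j$ when $a(i,j)\neq0$ is controlled by $G$, and
\item $\sum_{i\in I}|a(i,j)|\leq1$ for every $j\in J$.
\end{enumerate}
Then for every Borel function $f:J\to[0,1]$ there is a Borel function $g:J\to\{0,1\}$ such that
\[
\bigg|\sum_{j\in J}a(i,j)(g(j)-f(j))\bigg|\leq C
\]
for every $i\in I$.
\end{definition}

Note that $C$-rounding passes from $G$ to every graph that it controls.

\begin{definition}[\cite{EleTim26}]
The graph $G$ is \emph{uniformly Borel amenable} if for every $\eps>0$ there are an $N\in\mathbb{N}$ and a Borel family $(p_x)_{x\in X}$ of probability measures such that $p_x$ is supported on the ball of radius $N$ around $x$ and $\|p_x-p_y\|_1\leq\eps$ whenever $x$ and $y$ are adjacent.
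\end{definition}

\begin{example}\label{E-Schreier}
Let $\Gamma$ be an amenable group with finite symmetric generating set $K$, acting in a Borel way on $X$. The Schreier graph joins $x$ to $sx$ when $s\in K$ and $sx\neq x$. It is uniformly Borel amenable, as we can take $p_x=|F|^{-1}\sum_{t\in F}\delta_{tx}$ for a nonempty finite set $F\subseteq\Gamma$ satisfying $|Fs\triangle F|\leq\eps|F|$ for all $s\in K$. Graphs of subexponential growth are also uniformly Borel amenable (see \cite{EleTim26}).
\end{example}

\begin{theorem}\label{T-rounding}
If $G$ is uniformly Borel amenable then it has $4$-rounding.
\end{theorem}

\begin{proof}
Let $a$ and $f$ be as in Definition~\ref{D-rounding}. Let $\pi$ and $R$ witness the control, and let $r\geq1$ be an integer bounding the number of nonzero entries in each row and each column of $a$. Take $(p_x)_{x\in X}$ and $N$ as given by uniform Borel amenability for $\eps=1/(rR)$, and write $p_v=p_{\pi(v)}$ for $v\in I\sqcup J$. Then
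\begin{equation}\label{E-Reiter}
\|p_i-p_j\|_1\leq 1/r\quad\text{whenever }a(i,j)\neq0.
\end{equation}
For $z\in X$ set $J_z=\{j\in J:p_j(z)>0\}$. These sets have uniformly bounded cardinality, and $J_z\cap J_{z'}=\emptyset$ when $d(z,z')>2N$. We can thus partition $X$ into Borel sets $X_1,\dots,X_q$ so that for each $t$ the sets $J_z$ for $z\in X_t$ are pairwise disjoint.

We will modify $f$ in a sequence of rounds. Call $j$ \emph{floating} if the current value of $f(j)$ lies in $(0,1)$. Only floating values will be changed. Each nonzero entry of $a$ is initially \emph{live} and has \emph{charge} zero, and at some point it may die. We write $a'$ for the matrix obtained from $a$ by replacing the entries that are currently dead with zeros. A round consists of three steps.

\emph{Step 1.} For $t=1,\dots,q$ in turn we do the following, simultaneously for all $z\in X_t$. As long as the columns of $a'$ indexed by the floating elements of $J_z$ are linearly dependent, we add to $f$ a multiple of a linear dependence, chosen so that all values stay in $[0,1]$ and one more of them reaches $\{0,1\}$. These operations do not change $a'f$. Since the set of floating elements can only shrink, at the end of the step the columns of $a'$ indexed by the floating elements of $J_z$ are linearly independent for every $z\in X$.

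\emph{Step 2.} For each $z$, these columns contain a nonsingular square submatrix of full size. By looking at a nonzero term of its determinant we find an injection $\varphi_z$ from the floating elements of $J_z$ into $I$ such that every entry $(\varphi_z(j),j)$ is live. We increase the charge of each entry $(i,j)$ by
\[
\sum_{z\,:\,\varphi_z(j)=i}p_j(z).
\]
Every floating column receives a total of $1$. For given $i$ and $z$ there is at most one $j$ with $\varphi_z(j)=i$, and so by (\ref{E-Reiter}) row $i$ receives a total of at most
\[
\sum_{z\in X}\bigg(p_i(z)+\sum_{j\,:\,a(i,j)\neq0}|p_j(z)-p_i(z)|\bigg)\leq2.
\]

\emph{Step 3.} Every live entry $(i,j)$ whose charge is at least $r|a(i,j)|$ dies.

The charge of a nonzero entry $(i,j)$ never exceeds $r|a(i,j)|+1$, so that the total charge of a column never exceeds $2r$. A column which is floating in Step~2 of round $n$ has by the end of that step received a total charge of $n$. It follows that after Step~1 of round $2r+1$ nothing is floating. Let $g$ be the resulting $\{0,1\}$-valued function.

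Fix an $i\in I$. Row $i$ has received a total charge of at most $4r$, and so its dead entries satisfy $\sum|a(i,j)|\leq4$. Since Step~1 preserves $a'f$, the total change in $\sum_ja(i,j)f(j)$ is the sum, over the dead entries $(i,j)$, of $a(i,j)$ times the net change in $f(j)$ after the death of that entry. This has absolute value at most $4$.
\end{proof}

\begin{definition}[\cite{ConJacMarSewTuc23}]
The \emph{asymptotic separation index} of $G$ is at most $s$ if for every $r\in\mathbb{N}$ there is a Borel partition $X=X_0\sqcup\cdots\sqcup X_s$ such that, for each $t$, the graph on $X_t$ which joins distinct points at distance at most $r$ has finite components.
\end{definition}

\begin{proposition}\label{P-asi}
If $G$ has asymptotic separation index at most $s$ then it has $(s+1)$-rounding.
\end{proposition}

\begin{proof}
For a finite matrix, the conclusion of Definition~\ref{D-rounding} holds with $C=1$ by the argument of \cite{BecFia81}. Indeed, as long as something is floating, the rows whose floating entries have absolute sum greater than $1$ are fewer than the floating columns. One can therefore make another value integral while preserving these rows, and each row changes by at most $1$ after it leaves this collection.

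Now let $a$, $f$, $\pi$, and $R$ be as in the previous proof, and take a partition as in the definition for $r=2R$. The inverse images under $\pi$ of the finite components partition $J$ into finite sets, and the support of a given row meets at most one of these for each $t=0,\dots,s$. It remains to round $f$ separately on each of these finite sets.
\end{proof}

\section{Rounding and independent sets}\label{S-independent}

Our aim here is Proposition~\ref{P-independent}. It will be important that its hypotheses involve the out-degree of a directed graph and not the in-degree. The reason that this is possible is the following lemma, whose proof is Linial's \cite{Lin92}.

\begin{lemma}\label{L-Linial}
For all sufficiently large $k\in\mathbb{N}$, every Borel directed graph with bounded degree and with out-degrees at most $k$ has a Borel proper vertex colouring with $k^3$ colours.
\end{lemma}

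\begin{proof}
It is enough to show that a Borel proper colouring with $M>k^3$ colours can be replaced by one with fewer colours. Set $n=\lceil\log_2M\rceil$ and take a prime $q$ with $kn<q\leq2kn$. Identify the colours with distinct polynomials of degree less than $n$ over $\mathbb{F}_q$, and write $P_v$ for the colour of $v$. For each $v$ there is a $t\in\mathbb{F}_q$ such that $P_v(t)\neq P_w(t)$ for all $w$ with $v\to w$. Giving $v$ the new colour $(t,P_v(t))$ yields a proper colouring with at most $4k^2n^2<4M^{2/3}n^2$ colours, and this is less than $M$ when $k$ is large.
\end{proof}

For a vertex $w$ of a directed graph we write $N[w]=\{w\}\cup\{v:v\to w\}$.

\begin{proposition}\label{P-independent}
Suppose that $G$ has $C$-rounding, and let $k$ be sufficiently large in terms of $C$. Consider a Borel directed graph on $V$ with out-degrees at most $k$ and a Borel family $(\mu_i)_{i\in I}$ of finitely supported measures on $V$. Suppose that
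\begin{enumerate}
\item the graph on $I\sqcup V$ consisting of the arcs and the pairs $\{i,v\}$ with $\mu_i(v)>0$ is controlled by $G$,
\item $\mu_i(V)\geq1/4$ for every $i\in I$, and
\item $\sum_{i\in I}\mu_i(N[w])\leq k^{-6}$ for every $w\in V$.
\end{enumerate}
Then there is an independent Borel set $H\subseteq V$ such that $\mu_i(H)>0$ for every $i\in I$.
\end{proposition}

\begin{proof}
We use the method of conditional expectations. For $f:V\to[0,1]$ and $i\in I$ set
\[
\Phi_i(f)=\sum_{v\in V}\mu_i(v)f(v)\bigg(1-\sum_{w\,:\,v\to w}f(w)\bigg).
\]
We start with the constant function $f=1/(2k)$, for which $\Phi_i(f)\geq1/(16k)$. By Lemma~\ref{L-Linial} we can partition $V$ into independent Borel sets $V_1,\dots,V_{k^3}$, and we will round $f$ on each of these in turn.

Since $V_t$ is independent, $\Phi_i$ is an affine function of $f|_{V_t}$ when the other values are held fixed. The coefficient of $f(w)$ for $w\in V_t$ is
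\[
\mu_i(w)\bigg(1-\sum_{u\,:\,w\to u}f(u)\bigg)-\sum_{v\,:\,v\to w}\mu_i(v)f(v),
\]
which has absolute value at most $k\mu_i(N[w])$. By (i) the matrix of these coefficients is controlled by $G$, and by (iii) its columns have $\ell^1$-norm at most $k^{-5}$. We can therefore make $f$ integral on $V_t$ while changing each $\Phi_i(f)$ by at most $Ck^{-5}$.

At the end $f$ takes values in $\{0,1\}$, and if $k>16C$ then $\Phi_i(f)\geq1/(16k)-Ck^{-2}>0$ for all $i$. Let $H$ be the set of all $v$ such that $f(v)=1$ and $f(w)=0$ whenever $v\to w$. This set is independent, and $\mu_i(H)\geq\Phi_i(f)>0$ for every $i$.
\end{proof}

\section{Rounding and absorption}\label{S-absorption}

\begin{definition}
Let $D,\ell\in\mathbb{N}$. A \emph{$(D,\ell)$-branching system} over $G$ is a standard Borel space $\Sigma$ of \emph{states}, equipped with a Borel relation of \emph{parent} and \emph{child} and a reflexive symmetric Borel relation of \emph{conflict}, such that
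\begin{enumerate}
\item every state either has exactly $\ell$ children or has none, in which case it is called a \emph{sink},
\item every state has at most $D$ parents,
\item every state conflicts with at most $D\ell$ states, and
\item the graph on $\Sigma$ formed by the two relations is controlled by $G$.
\end{enumerate}
A \emph{chain} is a finite or infinite sequence of states in which each term after the first is a child of the preceding one. It is \emph{simple} if no two terms whose indices differ by at least $2$ conflict, and \emph{complete} if it is infinite or ends at a sink.
\end{definition}

We say that two sets or sequences of states conflict if a member of one conflicts with a member of the other.

\begin{theorem}\label{T-absorption}
Suppose that $G$ has $C$-rounding. Let $D\in\mathbb{N}$, and let $\ell$ be sufficiently large in terms of $C$ and $D$. Let $\Sigma$ be a $(D,\ell)$-branching system over $G$, controlled via $\pi$ with constant $R$. Let $S\subseteq\Sigma$ be a Borel set such that $d(\pi(s),\pi(s'))>500R$ for all distinct $s,s'\in S$. Then there is a Borel family of complete simple chains, one starting at each $s\in S$, no two of which conflict.
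\end{theorem}

\begin{proof}
Set $T=8$ and $m=80$. The constants implicit in the notation $O(\cdot)$ will depend only on $D$, and we increase $\ell$ as necessary without comment. We will repeatedly use the fact that at most $D^n$ chains with $n$ steps end at a given state. The auxiliary objects below are chains of bounded length, and we map each of them to $X$ by applying $\pi$ to its last term. This will verify condition (i) in both of our applications of Proposition~\ref{P-independent}.

\emph{Routes.} Given a state $u_0$, form a random chain $u_0,u_1,\dots$ by choosing each term uniformly among the children of the preceding one, stopping if a sink is reached. For $j\geq i+2$, the probability that $u_j$ exists and conflicts with $u_i$, given $u_0,\dots,u_i$, is at most $D\ell(D/\ell)^{j-i}\leq D^3/\ell$. Hence
\begin{equation}\label{E-simple}
\begin{gathered}
\text{a random chain run for at most $3m$ steps}\\
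\text{is simple with probability $1-O(1/\ell)$.}
\end{gathered}
\end{equation}

Let $h$ be a chain with at most $m$ terms, and write $h_0$ for its last term. A \emph{route} of $h$ is a possible outcome $(h_0,\dots,h_n)$ of running the random chain from $h_0$ for $2m$ steps, so that either $n=2m$ or $h_n$ is a sink. The route is \emph{safe} if $h$ followed by $h_1,\dots,h_n$ is simple. We say that $h$ is \emph{good} if its random route is safe with probability at least $3/4$. By (\ref{E-simple}), every chain with a single term is good. A route is \emph{valid} if it is safe and either ends at a sink or is such that $(h_{m+1},\dots,h_{2m})$ is good.

By applying (\ref{E-simple}) to the random chain from $h_{m+1}$ and using Markov's inequality, we see that the probability that $(h_{m+1},\dots,h_{2m})$ exists and is not good is $O(1/\ell)$. Thus the random route of a good chain is valid with probability at least $2/3$.

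\emph{Hubs and stems.} A \emph{block} is either a simple chain with at most $m$ terms which ends at a sink, or a good chain with exactly $m$ terms which does not end at a sink. If a valid route has $n>m$ steps then $(h_{m+1},\dots,h_n)$ is a block, which we call the block of the route. Let $V$ be the formal disjoint union of the set of blocks and the set $S$, whose members we regard as chains with a single term. The \emph{hubs} are the members of $S$ and the blocks which do not end at a sink. Every hub is good.

A hub is \emph{easy} if it has a valid route with at most $T$ steps. A \emph{stem} of a hub $h$ which is not easy consists of $h$ together with a chain $(h_0,\dots,h_T)$ such that the random route of $h$, conditioned to begin with this chain, is valid with probability at least $1/2$. The random route begins with a given stem with probability $\ell^{-T}$, and it is valid with probability at least $2/3$. Therefore
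\begin{equation}\label{E-stems}
\text{every hub which is not easy has at least $\ell^T/3$ stems.}
\end{equation}
Write $\mathbb{P}_i$ for the law of the random route conditioned to begin with the stem $i$. Let $I$ be the set of all stems which do not extend to a valid route with at most $m$ steps. For $i\in I$ and $v\in V$, let $\mu_i(v)$ be the $\mathbb{P}_i$-probability that the route is valid and has block $v$. Then $\mu_i(V)\geq1/2$.

For a state $z$ and $T\leq n\leq2m$, there are only $O(1)$ ways of choosing a hub together with a chain $(h_0,\dots,h_n)$ that ends at $z$. Consequently
\begin{equation}\label{E-backward}
\sum_{i\in I}\mathbb{P}_i(h_n=z)=O(\ell^{T-n}).
\end{equation}

\emph{Reserving the hubs.} For a hub $h$, let $A(h)$ be the set of states that can be reached from $h_0$ in at most $T$ steps, and $B(h)$ the set of those that can be reached in at most $m$ steps. Both sets contain $h_0$. For distinct $v,w\in V$ we write $v\to w$ if $w$ is a hub and either
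\begin{enumerate}
\item[(a)] $v$ conflicts with $A(w)$, or
\item[(b)] $v$ is a hub and $A(v)$ conflicts with $B(w)$.
\end{enumerate}
A given state belongs to $B(w)$ for only $O(1)$ hubs $w$. The out-degrees are thus $O(\ell^{T+1})$, and so they are at most $k:=\ell^{10}$.

Fix a $w\in V$ and consider a valid route whose block $v$ lies in $N[w]$. If $v=w$ then $h_{m+1}$ is the first term of $w$. If (a) holds, then for some $n>m$ the term $h_n$ is one of the $O(\ell^{T+1})$ states which conflict with $A(w)$. If (b) holds, then one of the $O(\ell^{m+1})$ states which conflict with $B(w)$ can be reached from $h_{2m}$ in at most $T$ steps, and this confines $h_{2m}$ to a set of $O(\ell^{m+1})$ states. By (\ref{E-backward}) it follows that
\begin{equation}\label{E-mass}
\sum_{i\in I}\mu_i(N[w])=O\big(\ell^{T-m-1}+\ell^{2T-m}+\ell^{T+1-m}\big)=O(\ell^{-64}),
\end{equation}
which is at most $k^{-6}$.

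Let $V'$ be the set of blocks which are not adjacent, in either direction, to a member of $S$. If $s\in S$ is adjacent to a block in the support of $\mu_i$, where $i$ is a stem of $h$, then
\[
d(\pi(s),\pi(h_0))\leq(3m+T+1)R=249R.
\]
For a given $i$ there is thus at most one such $s$. Since $s$ has out-degree at most $k$, we obtain from (\ref{E-mass}) that $\mu_i(V')\geq1/2-(k+1)k^{-6}\geq1/4$. By Proposition~\ref{P-independent} there is an independent Borel set $H'\subseteq V'$ with $\mu_i(H')>0$ for all $i\in I$. The separation hypothesis also shows that $S$ is independent, and so $H=H'\cup S$ is independent.

\emph{Choosing the routes.} For every stem $i$ of a hub in $H$ we can now choose a valid route $\omega_i$ which extends $i$ and either has at most $m$ steps or has its block in $H'$. By the \emph{tail} of a route we mean the set of its terms with index greater than $T$. Join two distinct stems $i$ and $i'$ by arcs in both directions if the tails of $\omega_i$ and $\omega_{i'}$ conflict. A given state lies in the tail of $\omega_i$ for only $O(1)$ stems $i$, and so the out-degrees are at most $K\ell$ for some $K\in\mathbb{N}$ depending only on $D$.

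For each hub $h\in H$ which is not easy, let $\nu_h$ be the uniform probability measure on its stems. By (\ref{E-stems}), for every stem $i$ we have
\[
\sum_h\nu_h(N[i])\leq3(K\ell+1)\ell^{-8}\leq(K\ell)^{-6}.
\]
A second application of Proposition~\ref{P-independent} gives an independent Borel set which contains a stem of each of these hubs. Pick one such stem $i$ for each $h$ and set $\omega(h)=\omega_i$. For an easy hub $h\in H$, let $\omega(h)$ be a valid route with at most $T$ steps. Every hub $h\in H$ now has a valid route $\omega(h)$ whose block, if it has one, lies in $H'$, and the tails of the routes of distinct hubs do not conflict.

\emph{Forming the chains.} If $\omega(h)$ does not end at a sink then its block is a hub in $H'$, which we call the \emph{successor} of $h$. Distinct hubs have distinct successors, because their tails do not conflict, and no member of $S$ is a successor. Starting from $s\in S$, we pass repeatedly to the successor for as long as possible and concatenate the corresponding routes. This gives a complete chain beginning at $s$. No hub is used twice, either in one chain or in two different ones.

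Each route is simple, and so it remains to examine a conflict between a term $g_j$ of $\omega(g)$ and a term $h_n$ of $\omega(h)$, where $g$ and $h$ are distinct hubs in $H$. These terms cannot both lie in tails, and so we may assume that $n\leq T$, in which case $h_n\in A(h)$. If $j\leq m$ then $g_j\in B(g)$ and hence $h\to g$, contradicting the independence of $H$. Thus $g_j$ is a term of the block $v$ of $\omega(g)$. Since $v\in H$ and $v$ conflicts with $A(h)$, independence forces $v=h$, so that $h$ is the successor of $g$. As $\omega(h)$ is safe, the terms $g_j$ and $h_n$ then occupy equal or consecutive positions in the concatenation of $\omega(g)$ and $\omega(h)$. We conclude that the chains are simple and that no two of them conflict.
\end{proof}

\section{Vizing chains and branching}\label{S-chains}

Throughout this section $G$ has maximum degree at most $\Delta$, and a \emph{partial colouring} is a proper colouring of some of the edges with colours in $\{1,\dots,\Delta+1\}$. We fix a Borel partial colouring $c$ and an $\ell\in\mathbb{N}$. The constructions are a variant of those in \cite{Viz64,GrePik20,Ber22,Chr23}, arranged so that everything is defined in terms of the single colouring $c$.

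A colour is \emph{missing} at a vertex if it appears on no incident edge. Write $\phi(v)$ for the least colour which is missing at $v$ under $c$. For distinct colours $\alpha$ and $\beta$, the \emph{$(\alpha,\beta)$-components} are the components of the graph on $X$ formed by the edges with these colours. A vertex at which $\alpha$ or $\beta$ is missing is an \emph{end} of its component. Each component has at most two ends, and a component with an end is a finite or infinite path.

\begin{definition}
A \emph{state} is a tuple $\sigma=(x,y_0,\dots,y_k,\alpha,\beta)$ in which $y_0,\dots,y_k$ are distinct neighbours of $x$ and $\alpha,\beta$ are colours, possibly equal, such that $\beta$ is missing at $y_k$ under $c$. The \emph{centre} of $\sigma$ is $x$ and its \emph{fan} is $\{x,y_0,\dots,y_k\}$. We write $P(\sigma)=z_0z_1\cdots z_q$ for the longest path with at most $2\ell$ edges which starts at $z_0=y_k$ and is coloured $\alpha,\beta,\alpha,\dots$ by $c$. We call $\sigma$ \emph{short} if $q<2\ell$. The \emph{support} $\supp\sigma$ is the union of the fan and the vertex set of $P(\sigma)$.
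\end{definition}

There is a $D_0$, depending only on $\Delta$, such that
\begin{equation}\label{E-supports}
\text{every vertex lies in the supports of at most $D_0$ states.}
\end{equation}
Indeed, if $v\in\supp\sigma$ then either $v$ is within distance $1$ of the centre, or $\alpha\neq\beta$ and $y_k$ is one of the at most two ends of the $(\alpha,\beta)$-component of $v$.

\begin{definition}
Let $c'$ be a partial colouring. A state $\sigma$ as above is \emph{$c'$-admissible} if the following hold under $c'$:
\begin{enumerate}
\item[(A1)] $xy_0$ is uncoloured, and for each $j<k$ the edge $xy_{j+1}$ has a colour which is missing at $y_j$,
\item[(A2)] $\alpha$ is missing at $x$ and $\beta$ is missing at $y_k$,
\item[(A3)] the edges of $P(\sigma)$ have the same colours as under $c$, and if $\sigma$ is short then the next colour in the sequence $\alpha,\beta,\alpha,\dots$ is missing at $z_q$,
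\item[(A4)] $P(\sigma)$ does not contain $x$, nor any $y_j$ such that $j<k$ and $c'(xy_{j+1})=\beta$.
\end{enumerate}
\end{definition}

Given a $c'$-admissible state $\sigma$, we modify $c'$ by the following \emph{move}. We first give $xy_j$ the colour $c'(xy_{j+1})$ for each $j<k$ and uncolour $xy_k$. If $\sigma$ is short, we next interchange $\alpha$ and $\beta$ on $P(\sigma)$. Otherwise we choose an index $1\leq i\leq2\ell-1$ at which to \emph{cut}, uncolour $z_iz_{i+1}$, and interchange $\alpha$ and $\beta$ on $z_0\cdots z_i$. Finally we give $xy_k$ the colour $\alpha$.

\begin{lemma}\label{L-move}
The result of a move is a partial colouring. The move changes only edges with both endpoints in $\supp\sigma$. It adds $xy_0$ to the set of coloured edges, and removes only the edge $z_iz_{i+1}$ at which it cuts, if there is one.
\end{lemma}

\begin{proof}
Only properness requires an argument. By (A1) the first operation preserves properness. It also preserves (A2), and it does not affect the edges of $P(\sigma)$ because $x\notin P(\sigma)$. If $\sigma$ is short and $z_q=y_j$ for some $j<k$, then the colour which $z_q$ acquires is not $\alpha$, by (A2), and is not $\beta$, by (A4). Thus (A3) is preserved as well. Consequently the path on which we interchange $\alpha$ and $\beta$ is either a single vertex at which $\alpha$ is missing, or an entire $(\alpha,\beta)$-component of the current colouring whose first edge has colour $\alpha$. The interchange therefore preserves properness and leaves $\alpha$ missing at both $y_k$ and $x$.
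\end{proof}

We next define states which will start or continue a sequence of moves. Let $xy_0$ be an edge. We assume either that it is uncoloured under $c$, or that $c(xy_0)=a$ and we are given a second colour $b\neq a$ which appears at $x$. In the first situation all references to $a$ and $b$ are to be ignored. Define $y_1,y_2,\dots$ recursively by $c(xy_{j+1})=\phi(y_j)$, stopping at the first $n$ for which the colour $\delta=\phi(y_n)$ falls under one of the following cases, and define a state $\tau$ accordingly:
\begin{enumerate}
\item[(1)] $\delta$ is missing at $x$, or $\delta=b$. Set $\tau=(x,y_0,\dots,y_n,\delta,\delta)$.
\item[(2)] $\delta=a$. Set $\tau=(x,y_0,\dots,y_n,b,a)$.
\item[(3)] $\delta=\phi(y_j)$ for some $j<n$. Put $\gamma=\phi(x)$. If $y_j$ is not in the $(\gamma,\delta)$-component of $x$ then set $\tau=(x,y_0,\dots,y_j,\gamma,\delta)$, and otherwise set $\tau=(x,y_0,\dots,y_n,\gamma,\delta)$.
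\end{enumerate}
The edges $xy_1,\dots,xy_n$ have distinct colours, none equal to $a$ or $b$. Hence the vertices $y_0,\dots,y_n$ are distinct and the process does stop.

When $xy_0$ is uncoloured we write $\tau(x,y_0)$ for this state. When $\sigma$ is a state which is not short, with $P(\sigma)=z_0\cdots z_{2\ell}$, and $1\leq i\leq2\ell-1$, we write $\tau_i(\sigma)$ for the state obtained from
\[
x=z_i,\qquad y_0=z_{i+1},\qquad a=c(z_iz_{i+1}),\qquad b=c(z_{i-1}z_i).
\]
We say that $i$ is \emph{usable} for $\sigma$ if $\supp\tau_i(\sigma)$ is disjoint from the fan of $\sigma$ and $z_i$ is not adjacent in $G$ to an end of the $(a,b)$-component of $c$ containing $P(\sigma)$.

\begin{lemma}\label{L-admissible}
If $xy_0$ is uncoloured under $c$ then $\tau(x,y_0)$ is $c$-admissible. Suppose now that $\sigma$ is $c'$-admissible and not short, that $i$ is usable for $\sigma$, and that $c'$ agrees with $c$ on all edges which meet $\supp\tau_i(\sigma)$. Let $c''$ be obtained from $c'$ by the move for $\sigma$ which cuts at $i$. Then $\tau_i(\sigma)$ is $c''$-admissible.
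\end{lemma}

\begin{proof}
We prove the second assertion. The first follows by the same argument, with $c''=c$ and without case (2).

Write $\tau=\tau_i(\sigma)$ and use the notation from its construction, so that $x=z_i$. Since $\supp\tau$ avoids the fan of $\sigma$, on the edges meeting $\supp\tau$ the colouring $c''$ differs from $c$ only in that $z_iz_{i+1}$ is uncoloured and $a$ and $b$ are interchanged on $z_0\cdots z_i$. Moreover $z_0\notin\supp\tau$. It follows that every colour which is missing at a vertex of $\supp\tau$ under $c$ is still missing there under $c''$, and that in addition $b$ is now missing at $x$. This gives (A1), (A2), and the second half of (A3) in all three cases.

In case (1) the path $P(\tau)$ consists of the single vertex $y_n$, and there is nothing more to check.

In case (2) the vertex $y_n$ is adjacent to $z_i$ and is an end of its $(a,b)$-component under $c$. By usability this is not the component containing $P(\sigma)$. Thus $P(\tau)$ avoids $x$ and its colours are unchanged. None of the edges $xy_1,\dots,xy_n$ has colour $a$, and so (A3) and (A4) hold.

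In case (3) neither $\gamma$ nor $\delta$ is equal to $a$ or $b$, so that the colours on $P(\tau)$ are unchanged. Each of the distinct vertices $x$, $y_j$, and $y_n$ is an end of its $(\gamma,\delta)$-component under $c$, and so the component of $x$ contains at most one of $y_j$ and $y_n$. By construction, $P(\tau)$ therefore lies outside of this component. The only edge at $x$ with colour $\delta$ is $xy_{j+1}$. If $y_{j+1}$ belongs to the fan of $\tau$ then $y_j$ lies in the component of $x$, and hence not on $P(\tau)$. This verifies (A4).
\end{proof}

For a state $\sigma$ which is not short, the states $\tau_i(\sigma)$ have distinct centres. By (\ref{E-supports}), at most $(\Delta+1)D_0+2\Delta$ indices fail to be usable. If $\ell>(\Delta+1)D_0+2\Delta$ we can thus declare the children of $\sigma$ to be the states $\tau_i(\sigma)$ for the first $\ell$ usable indices $i$. Short states are sinks. Two states conflict if their supports intersect.

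\begin{proposition}\label{P-branching}
For $\ell>(\Delta+1)D_0+2\Delta$ the states form a $(3D_0,\ell)$-branching system over $G$, controlled with constant $4\ell+2$ by the map sending each state to its centre.
\end{proposition}

\begin{proof}
The centre of a child lies in the support of each of its parents, and so by (\ref{E-supports}) a state has at most $D_0$ parents. A support has at most $2\ell+\Delta+1\leq3\ell$ elements, and so a state conflicts with at most $3D_0\ell$ states. Finally, the support of a state lies within distance $2\ell+1$ of its centre.
\end{proof}

\section{Absorption and edge colourings}\label{S-colouring}

\begin{theorem}\label{T-Vizing}
Suppose that $G$ has maximum degree at most $\Delta$ and has $C$-rounding for some $C$. Then $G$ has a Borel proper edge colouring with $\Delta+1$ colours.
\end{theorem}

\begin{proof}
Choose $\ell$ large enough for Proposition~\ref{P-branching}, and for Theorem~\ref{T-absorption} with $D=3D_0$. Set $R=4\ell+2$. Partition the edges of $G$ into Borel sets $E_1,\dots,E_N$ so that distinct edges in the same set are at distance greater than $500R$. By induction it is enough to show that, given a Borel partial colouring $c$ with domain $E_1\cup\dots\cup E_{t-1}$, there is one with domain $E=E_1\cup\dots\cup E_t$.

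Form the branching system associated to $c$. Orient the edges in $E_t$ in a Borel way, and let $S$ be the set of states $\tau(x,y_0)$ for $xy_0\in E_t$. By Theorem~\ref{T-absorption} there is a Borel family of complete simple chains, one starting at each member of $S$, such that states from different chains have disjoint supports.

Consider one of these chains $\sigma_0,\sigma_1,\dots$ and set $c_0=c$. By Lemma~\ref{L-admissible} the state $\sigma_0$ is $c_0$-admissible. Suppose that $\sigma_n$ is $c_n$-admissible and that $c_n$ differs from $c$ only on edges with both endpoints in $\supp\sigma_0\cup\dots\cup\supp\sigma_{n-1}$. Let $c_{n+1}$ be obtained from $c_n$ by the move for $\sigma_n$. If $\sigma_n$ is not a sink, we cut at the index $i$ for which $\sigma_{n+1}=\tau_i(\sigma_n)$. Since the chain is simple, $c_n$ agrees with $c$ on all edges which meet $\supp\sigma_{n+1}$, and so $\sigma_{n+1}$ is $c_{n+1}$-admissible by Lemma~\ref{L-admissible}. The recursion thus continues along the whole chain.

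The moves along one chain do not change any edge which meets the support of a state in another. We may therefore perform them on all of the chains simultaneously, and we write $c_n$ now for the Borel partial colouring obtained after $n$ steps. By simplicity a given edge is involved in at most two moves, and so the sequence $(c_n)$ is eventually constant at each edge. Its limit $c_\infty$ is a Borel partial colouring with domain contained in $E$. By Lemma~\ref{L-move}, the edges of $E$ which are uncoloured under $c_n$ are the edges $xy_0$ of the $n$th states of the chains, and a given edge can play this role for at most two values of $n$. Hence the domain of $c_\infty$ is all of $E$.
\end{proof}

Combining this with Theorem~\ref{T-rounding} and Example~\ref{E-Schreier} gives the following. For the second statement we use the fact that the graph in question is controlled by a Schreier graph of the amenable subgroup generated by $K$.

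\begin{corollary}\label{C-amenable}
Every uniformly Borel amenable graph of maximum degree $\Delta$ has a Borel proper edge colouring with $\Delta+1$ colours. So does every Borel graph of maximum degree $\Delta$ whose edges have the form $\{x,sx\}$ with $s\in K$, where $K$ is a finite subset of a countable amenable group acting in a Borel way on $X$.
\end{corollary}

For a locally finite Borel graph on a Polish space there is a comeagre Borel set, which is a union of components, on which the graph has asymptotic separation index at most $1$. This is proved in Section~4 of \cite{ConJacMarSewTuc23}, building on \cite{ConMil16}. Theorem~\ref{T-Vizing} and Proposition~\ref{P-asi} therefore yield:

\begin{corollary}\label{C-Baire}
Every Borel graph with maximum degree $\Delta$ and finite asymptotic separation index has a Borel proper edge colouring with $\Delta+1$ colours. Every Borel graph of maximum degree $\Delta$ on a Polish space has such a colouring on a comeagre Borel set which is a union of components.
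\end{corollary}

\begin{remark}
The number of colours in these corollaries cannot be lowered in general, as it already cannot for finite graphs. Some hypothesis is also needed in Theorem~\ref{T-Vizing}, and hyperfiniteness is not enough. Indeed for $\Delta\geq3$ the hyperfinite graphs of \cite{ConJacMarSewTuc20} which require $2\Delta-1$ colours fail to have $C$-rounding for every $C$.
\end{remark}

Rounding has served here as a substitute for the Lov\'asz local lemma. It applies because each variable in Proposition~\ref{P-independent} has a very small total influence on the constraints, and we do not know whether amenability can accomplish more.

\begin{problem}
Does the Borel version of the Lov\'asz local lemma, under a polynomial criterion, hold for constraint systems controlled by a uniformly Borel amenable graph?
\end{problem}

\end{document}
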